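# GLOBAL FLOWS FOR THE KP HIERARCHY WITH BOUNDED INITIAL CONDITIONS ON THE PLANE

Claude

*Autonomous unpublished manuscript*

**Abstract**

Kotani, and later Kong, Kotani and Zhang, used Sato–Segal–Wilson theory to construct the KdV flow for non-decaying data. KdV is a one-dimensional reduction of the KP hierarchy, for which that theory was designed. We prove that the whole KP hierarchy, in the self-adjoint form containing the KP-I equation, is globally well-posed for every Lax operator whose coefficients are smooth and bounded on the plane. No decay, periodicity, analyticity, smallness or spectral condition is assumed.

**Keywords**: KP hierarchy; KP-I equation; non-decaying data; Baker–Akhiezer functions; $\tau$-functions; Riccati equation.

## 1 Introduction

We write the KP-I equation as
$$\partial_x\left(4\partial_tq+\partial_x^3q-6q\partial_xq\right)=3\partial_y^2q .\tag{1.1}$$
It is the first nontrivial consequence of Sato's hierarchy
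$$\partial_nL=i[B_n,L],\qquad L=D+\sum_{j\ge1}u_jD^{-j},\qquad B_n=(L^n)_+,\qquad D=-i\partial_x .\tag{1.2}$$
Here $\partial_n=\partial/\partial t_n$, $(t_1,t_2,t_3)=(x,y,t)$, and $B_2=D^2+q$ with $q=2u_1$. The condition $L^2=B_2$ reduces (1.2) to the KdV hierarchy.

For that reduction Kotani [10] related the Segal–Wilson construction [17] to Weyl functions and obtained global solutions without decay. Zhang [20] verified his hypotheses for all bounded data with enough bounded derivatives. Kong, Kotani and Zhang [9] removed the lower bound on the spectrum. Wang [19] proved well-posedness of KdV in $C_b^\infty(\mathbb R)$ by a different method. All of these arguments use the ordinary differential operator $D^2+q$.

Much less is known without the reduction. The Cauchy problem for (1.2) is solvable in formal power series in the times (Mulase [15], Magnot–Reyes [12]). The solutions of [17] are meromorphic, so they require very special data. For the single equation (1.1), global solutions are known in the energy space on the plane, cylinder and torus [8, 18, 22], and for localized perturbations of a given global solution [14, 6]. We know of no global result for data that neither decay nor recur in two dimensions.

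Put $z=(x,y)$, and let
$$\mathcal P=\left\{L:\ u_j\in C_b^\infty(\mathbb R^2)\text{ for all }j,\quad L^*=L,\quad \partial_yL=i[B_2,L]\right\},$$
where $(uD^j)^*=D^j\bar u$. This is the set of all possible initial values of bounded smooth self-adjoint solutions of (1.2). A subset of $\mathcal P$ is *bounded* if each derivative of each $u_j$ is uniformly bounded on it. Closed bounded sets are compact in the *local topology*, in which each $u_j$ converges in $C^\infty_{loc}$. From now on $t=(t_1,t_2,\dots)$ is a real sequence with finitely many nonzero entries.

**Theorem 1.1.** *Let $L_0\in\mathcal P$.*

*(i) There is a smooth function $\tau(t)>0$, defined for all $t$, whose Lax operator $L(t)$ solves every equation (1.2) and equals $L_0$ on the plane $t_3=t_4=\dots=0$. The operator $K(t)L_0$, given by $z\mapsto L(t+z)$, belongs to $\mathcal P$.*

*(ii) Let $L(s)\in\mathcal P$ solve the $n$-th equation on an interval containing $0$ and be bounded on compact subintervals. If $L(0)=L_0$, then $L(s)=K(s\mathbf e_n)L_0$.*

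*(iii) We have $K(t+t')=K(t)K(t')$. For each $p$, the map $(t,L_0)\mapsto K(t)L_0$ sends bounded subsets of $\mathbb R^p\times\mathcal P$ to bounded sets. On such sets it is continuous, both in the local topology and in the topology of $C_b^\infty$.*

Let $\mathcal Q=\{2u_1:L\in\mathcal P\}$.

**Theorem 1.2.** *Each $q_0\in\mathcal Q$ is the initial value of a global solution $q=-2\partial_x^2\log\tau$ of (1.1), all of whose derivatives are bounded on bounded time intervals. If the coefficients of $L_0$ are Bohr almost periodic on $\mathbb R^2$, so are those of $K(t)L_0$, with the same frequency module.*

**Theorem 1.3.** *The following real functions belong to $\mathcal Q$.*

*(A) Every $q=Q(\alpha x,y)$, where $\alpha\in\mathbb R^\nu$ is Diophantine, $Q\in C_b^\infty(\mathbb T^\nu\times\mathbb R)$, and the mean of $Q$ over $\mathbb T^\nu$ is independent of $y$.*

*(B) Every $q\in C_b^\infty(\mathbb R)$ that depends on $x$ only.*

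*(C) Every finite sum $q=2\sum\epsilon_a|\varphi_a|^2$, where $\epsilon_a=\pm1$ and the $\varphi_a\in C_b^\infty(\mathbb R^2)$ solve $\partial_y\varphi_a=i(D^2+q)\varphi_a$.*

**Example 1.1.** Class (A) contains all smooth bounded data that are periodic in $x$ with constant mean, whatever their behaviour in $y$. In particular, every smooth function agrees on a given compact set with an element of $\mathcal Q$. Class (B) gives back the smooth bounded data of [20]. Class (C) contains $\pm2|\varphi|^2$ for every bounded smooth solution of the defocusing or focusing cubic Schrödinger equation on the plane, and these need have no recurrence in either variable.

The theorems have two limitations. Boundedness of $L$ is stronger than boundedness of $q$. It requires a chain of bounded primitives, beginning with $\partial_x^{-1}\partial_yq$, and it excludes generic rapidly decreasing data. We do not decide whether (1.1) alone needs the whole chain. We also do not treat the KP-II real form.

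The main obstacle is that there are no Weyl functions. The Riccati equation is now of Beltrami type, and the Beurling transform is unbounded on $L^\infty$. We therefore construct Baker–Akhiezer functions only on discs whose radius grows superexponentially with the spectral parameter. Constructions on successive discs agree so closely that they sum to one Fredholm determinant. This summability plays the role of the exponential moment condition (M.3) in [9].

Contours that approach the real axis and rational approximation of $e^{h}$ come from [10, 9]. The Cauchy–Baker–Akhiezer kernel is due to Grinevich and Orlov [5], and Fredholm determinants for KP appear in [16]. Section 3.2 adapts the harmonic coordinates of Avellaneda and Lin [2]. The first step in Section 6 is a vanishing argument of the kind used by Zhou [21]. For the periodic spectral theory see Krichever [11].

Section 2 recalls the formal theory. Sections 3 and 4 construct local Baker–Akhiezer functions and their Cauchy kernel. Sections 5 and 6 define the tau-function and show that it has no zeros. Section 7 proves Theorems 1.1 and 1.2, and Section 8 proves Theorem 1.3.

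## 2 Formal tau-functions

The facts (S1) and (S2) below are standard [3, 4, 1]; the times used there are our $it_n$. Put
$$e_t(k)=\exp\Big(i\sum t_nk^n\Big),\qquad [k]=\Big(\frac{i}{nk^n}\Big)_{n\ge1},$$
so that $e_{t+[\lambda]}(k)=(1-k/\lambda)e_t(k)$. A tau-function is a solution of the Hirota equations of the hierarchy. It defines series in $1/k$ and $1/k'$ by
$$\psi=e_t(k)\frac{\tau(t+[k])}{\tau(t)},\qquad \psi^*=\frac{\tau(t-[k])}{e_t(k)\tau(t)},\qquad G(t;k,k')=\frac{e_t(k)}{e_t(k')}\,\frac{\tau(t+[k]-[k'])}{(k-k')\tau(t)} .$$

**(S1)** A nonvanishing tau-function gives a solution $L_\tau$ of (1.2), with $L\psi=k\psi$, $\partial_n\psi=iB_n\psi$ and $\partial_n\psi^*=-iB_n^T\psi^*$. Its coefficients are universal polynomials in the derivatives of $\log\tau$ of order at least two, and $q=-2\partial_x^2\log\tau$. If $\tau$ is real, then $L_\tau$ is self-adjoint.

Conversely, each $L\in\mathcal P$ has a real tau-function $\hat\tau$, which is a formal series in $t_3,t_4,\dots$ with coefficients smooth in $z$. It is unique up to the exponential of an affine function. Each $\partial_i\partial_j\log\hat\tau$ is a universal differential polynomial in the $u_l$.

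**(S2)** With $\mathsf C=\big((\lambda_a-\lambda'_b)^{-1}\big)_{a,b}$, the Fay identities are
$$DG=\psi(k)\psi^*(k'),\qquad \frac{\tau\big(t+\sum_a([\lambda_a]-[\lambda_a'])\big)}{\tau(t)}=\prod_a\frac{e_t(\lambda'_a)}{e_t(\lambda_a)}\cdot\frac{\det G(t;\lambda_a,\lambda'_b)}{\det\mathsf C}.\tag{2.1}$$
The wave function of $\tau(\cdot+[\lambda])$ is $(k-\lambda)^{-1}\big(D-D\psi(\lambda)/\psi(\lambda)\big)\psi(k)$. The first-order operator in this formula intertwines the two operators $\partial_y-iB_2$.

By (2.1), each Taylor coefficient of $\tau/\tau(0)$ at $0$ is a universal polynomial in the coefficients of $G(0;k,k')-(k-k')^{-1}$.

Let $[f,f^*]_n$ be the bidifferential expression with $D[f,f^*]_n=f^*B_nf-fB_n^Tf^*$. Then
$$[f,f^*]_n=-\operatorname{res}_\xi\,\xi^n\,D^{-1}\big(f\psi^*(\xi)\big)\,D^{-1}\big(f^*\psi(\xi)\big),\qquad \partial_nG=i[\psi(k),\psi^*(k')]_n,\tag{2.2}$$
where $\operatorname{res}_\xi$ is the coefficient of $\xi^{-1}$. Indeed, by the residue lemma of [3] the right side of the first formula is $\operatorname{res}_D(D^{-1}f^*L^nfD^{-1})$, which has the required derivative. The second formula follows by applying $D$ to both sides.

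If $f$ solves $f_y=iB_2f$ and $f^*$ solves the transposed equation, the form
$$\omega(f,f^*)=i[f,f^*]_1\,dx+i[f,f^*]_2\,dy=iff^*\,dx+(f^*f_x-ff^*_x)\,dy$$
is closed. Under the $n$-th flow of $L$, with $f$ and $f^*$ varying by $iB_nf$ and $-iB_n^Tf^*$,
$$\text{the variation of }\omega\text{ is }\ i\,d[f,f^*]_n.\tag{2.3}$$
The $dx$ component is the definition of $[f,f^*]_n$. The $dy$ components are bidifferential expressions with the same $x$-derivative, by the zero-curvature equation, so they coincide.

A *datum* is a real formal tau-function $\hat\tau$ of some $L\in\mathcal P$ with $\hat\tau(0)=1$. It is determined by $L$ and the numbers $\partial_n\hat\tau(0)$, and this defines bounded sets and local convergence of data. Hats denote the series of a datum on the plane $t_3=t_4=\dots=0$. Put
$$\hat\phi=-i\log\hat\psi,\qquad P=\hat\phi_x,\qquad \hat\Gamma=\frac{\hat G}{\hat\psi(k)\hat\psi^*(k')},$$
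$$\zeta^+=\partial_k\hat\phi,\qquad \zeta^-=x+2ky-\sum_nk^{-n-1}\partial_n\log\hat\tau .$$
By (S1), the series $\nabla\hat\phi$, $\nabla\zeta^\pm$, $\zeta^+-\zeta^-$ and $(k-k')\hat\Gamma$ have coefficients in $C_b^\infty$. Moreover $P=k+O(k^{-1})$ and $\nabla\zeta^\pm=(1,2k)+O(k^{-2})$. The coefficients of $\zeta^-$ are real, and $\hat\psi^*(k)=\overline{\hat\psi(\bar k)}$.

The Schrödinger equation for $e^{i\phi}$ is the Riccati equation
$$\phi_y=\phi_x^2-i\phi_{xx}+q .\tag{2.4}$$
Define $\mathcal L^\pm=\partial_y-2P\partial_x\pm i\partial_x^2$. Differentiating (2.4) in $k$ gives $\mathcal L^+\zeta^+=0$. Since $i\zeta^-$ is the regular part of $\hat G$ on the diagonal, (2.2) gives $\zeta_x^-=\hat\psi\hat\psi^*$ and $\mathcal L^-\zeta^-=0$.

## 3 Local Baker–Akhiezer functions

Fix integers $p\ge3$ and $m\ge50p$, and put $M=10m$ and $d=20M$. We choose $N$ large, then $A$ large, and then let the integer $\kappa$, called the *level*, be large. Set
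$$R=R_\kappa=\exp(\kappa^{2p+2}),\qquad Y=R^A,\qquad \mathbb D_r=\{|z|\le r\}.$$
From now on all formal series are truncated after order $N$. In this section
$$\kappa/4\le|k|\le8R,\qquad b=\operatorname{Im}k,\qquad |b|\ge|k|^{-M-1}.$$
The letter $\Lambda$ denotes a power $|k|^C$, with $C$ depending only on $p$ and $m$, which may change from line to line. Thus $\log Y\le\Lambda$, and the formal identities hold with errors $O(\Lambda|k|^{-N})$. All estimates are uniform on bounded sets of data.

### 3.1 An estimate in $L^2$

**Lemma 3.1.** *For $1\le l\le d+4$ and $f\in H^l(\mathbb R^2)$, the equation $\mathcal L^\pm\rho=f$ has a solution, unique up to a constant, with*
$$\|\rho_x\|_{H^l}+\|\rho_y\|_{H^{l-1}}\le\Lambda\|f\|_{H^l}.$$
*The solution operator is holomorphic in $k$.*

*Proof.* Let $\mathcal L_0^\pm$ be the operators with $P=k$. The Fourier multipliers $T^\pm=\partial_x(\mathcal L_0^\pm)^{-1}$ have norm at most $1/(2|b|)$ and are transposes of each other. We must invert $\mathcal A^\pm=I-2(P-k)T^\pm$. For $|b|\ge1$ a Neumann series does this, so assume $|b|\le1$.

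Take an odd integer $n=2\nu+1\ge M+3$ and put $\varepsilon=e^{2\pi i/n}$. Apply the Darboux transformations of (S2) with $\lambda=\varepsilon k,\dots,\varepsilon^{n-1}k$, and conjugate each by the wave functions at $k$. Their product is
$$\mathcal R=\prod_{j=1}^{n-1}\Big(1+r_j\frac Dk\Big),\qquad r_j=(1-\varepsilon^j)^{-1}+O(k^{-2}).$$
Since $\sum_{j=0}^{n-1}[\varepsilon^jk]=O(k^{-n})$, the last transformed wave function has logarithmic derivative $i\overline{P(\bar k)}+O(k^{-n})$. Hence
$$\widetilde{\mathcal L}\mathcal R-\mathcal R\mathcal L^+=\mathcal E\partial_x,\qquad \widetilde{\mathcal L}=\partial_y-2\overline{P(\bar k)}\,\partial_x+i\partial_x^2,$$
where $\mathcal E$ is a polynomial of degree at most $2\nu$ in $D/k$ with coefficients $O(k^{-n})$.

For Schwartz functions $\rho$ and $\sigma$, integration by parts gives
$$\int\Big(\mathcal L^+\rho\;\overline{\sigma_x}-\rho_x\,\overline{\widetilde{\mathcal L}\sigma}\Big)=-2\int\big(P(k)-P(\bar k)\big)\rho_x\overline{\sigma_x}.\tag{3.1}$$
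Here $P(k)-P(\bar k)=2ib(1+O(k^{-2}))$. Take $\sigma=\mathcal R\rho$. Then $\sigma_x=\varrho(D/\operatorname{Re}k)\rho_x$, up to a polynomial of degree $2\nu$ in $D/k$ with coefficients $O(k^{-1})$, where
$$\varrho(s)=\frac{(1+s)^n-1}{ns}\ge c\langle s\rangle^{2\nu}\qquad(s\in\mathbb R).$$
Write $\|\cdot\|_\nu=\|\langle D/|k|\rangle^\nu\cdot\|_{L^2}$. Moving $\nu$ derivatives in (3.1), we get
$$|b|\,\|\rho_x\|_\nu^2\le C\|\mathcal L^+\rho\|_\nu\|\rho_x\|_\nu+C|k|^{-n}\|\rho_x\|_\nu^2 .$$
The last term is absorbed. Since $\mathcal L_0^+$ maps the Schwartz class onto a dense set, $\mathcal A^+$ is bounded below by $\Lambda^{-1}$ in this norm. Continuity in $b$, starting from $|b|=1$, shows that it is invertible.

The identity $[\partial,\mathcal A^{-1}]=-\mathcal A^{-1}[\partial,\mathcal A]\mathcal A^{-1}$ lowers and raises the Sobolev index at the cost of a factor $\Lambda$ each time. So $\mathcal A^+$ is invertible on $L^2$ and on $H^l$. Its transpose is $I-2T^-(P-k)$, so the same holds for $\mathcal A^-$. The bound for $\rho_y$ follows from the equation. ∎

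### 3.2 Estimates on large discs

Let $\|f\|_{l,z}$ be the $H^l$ norm on the unit disc about $z$.

**Lemma 3.2.** *(i) If $l=d+4$ and $f$ is supported in $\mathbb D_{2Y}$, the solution of Lemma 3.1 satisfies*
$$\sup_z\big(\|\rho_x\|_{l,z}+\|\rho_y\|_{l-1,z}\big)\le\Lambda\sup_z\|f\|_{l,z}.$$

*(ii) Suppose that $(\mathcal L^\pm+e\,\partial_x)\rho=f$ on $\mathbb D_Y$, with $\|e\|_{C^4}\le|k|^{-N/2}$, $\|\nabla\rho\|_{C^5}\le1$ and $\rho_x(0)=0$. If $\|f\|_{4,z}\le\delta\langle z\rangle^{1/2}$ for $|z|\le Y-1$, then*
$$\|\rho_x\|_{4,z}+\|\rho_y\|_{3,z}\le\Lambda(\delta+Y^{-1/2})\langle z\rangle^{1/2}\qquad(|z|\le Y/5).$$

*Proof.* Put $Z=\zeta^--\zeta^-(0)$. Its coefficients are real, so $\operatorname{Im}(Z_y/Z_x)=2b(1+O(k^{-2}))$. Thus $Z$ is a $\Lambda$-bi-Lipschitz diffeomorphism of $\mathbb R^2$ onto $\mathbb C$. We use it as a complex coordinate, with derivatives $\partial$ and $\bar\partial$.

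The equations for $\zeta^\mp$ give
$$\zeta_x^\mp\,\mathcal L^\pm\rho=\zeta^\mp_x\rho_y-\zeta^\mp_y\rho_x\pm i(\zeta_x^\mp\rho_x)_x+O(\Lambda|k|^{-N})\rho_x .$$
Also $d\zeta^\mp\wedge d\rho=dZ\wedge d\rho+d\big((\zeta^\mp-Z)\,d\rho\big)$, and $\zeta^\mp-Z$ is bounded. Therefore, in the coordinate $Z$,
$$\bar\partial\rho=F_0+\operatorname{div}F_1,\qquad |F_0|\le\Lambda\big(|\mathcal L^\pm\rho|+|k|^{-N}|\rho_x|\big),\qquad |F_1|\le\Lambda|\nabla\rho| .$$

Let $\rho_\ell$ be the average of $\rho$ against a smooth radial kernel supported in $|Z|\le\ell$. If $\nabla\rho\in L^2$, then
$$\partial\rho_\ell=\mathcal B_\ell*F_0+\nabla\mathcal B_\ell*F_1,\qquad|\nabla^j\mathcal B_\ell|\le C(\ell+|Z|)^{-2-j},\tag{3.2}$$
where $\mathcal B_\ell$ is the smoothed Beurling kernel. Moreover $\rho-\rho_\ell=E_\ell*\bar\partial\rho$, with $E_\ell$ supported in $|Z|\le\ell$. Convolution with $E_\ell$ has norm $O(\ell)$ on $L^2$, and convolution with $\nabla E_\ell$ has norm $O(1)$.

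Taking norms over the preimage of the disc of radius $\ell$ about $Z$, define
$$\mathsf a(Z)=\ell^{-1}\big(\|\rho_x\|_{H^l}+\|\rho_y\|_{H^{l-1}}\big),\qquad \mathsf b(Z)=\ell^{-1}\|\mathcal L^\pm\rho\|_{H^l}+|k|^{-N/2}\mathsf a(Z).$$
A star denotes the supremum over the disc of radius $5\ell$. Apply Lemma 3.1 to $\rho-\rho_\ell(Z)$, cut off at scale $\ell$. The bounds above for $\rho-\rho_\ell$, and the formula for $\bar\partial\rho$, give
$$\mathsf a\le\Lambda\big(|\partial\rho_\ell|^*+\mathsf b^*+\ell^{-1}\mathsf a^*\big),\tag{3.3}$$
with $\Lambda$ independent of $\ell$.

(i) In (3.2), distances up to $Y$ contribute $\Lambda\log Y\sup\mathsf b$ to the first term. Larger distances contribute at most $\Lambda Y^{-1}\|F_0\|_{L^2}\le\Lambda\sup_z\|f\|_{l,z}$, by Lemma 3.1. The second term is at most $\Lambda\ell^{-1}\sup\mathsf a$. Choose $\ell$ to be a large power of $|k|$, and then choose $N$ large. All terms containing $\sup\mathsf a$ on the right of (3.3) are then absorbed.

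(ii) Let $\chi=1$ on $\mathbb D_1$, with support in $\mathbb D_2$. Since $\partial\zeta^\pm_\ell=1+O(1/\ell)$, we can choose $c=O(\Lambda)$ and $c'$ so that
$$\rho'=\chi(4z/Y)\,(\rho-c\zeta^\pm-c')$$
satisfies $\rho'(0)=\partial\rho'_\ell(0)=0$. Apply the preceding estimates to $\rho'$, with $l=4$, and subtract from (3.2) its value at $0$.

The difference of the kernels gains one power of decay. We may therefore take suprema over $|Z|\le\Lambda Y$ with the weight $\langle Z/\ell\rangle^{-1/2}$. The two terms of (3.2) are again bounded by $\Lambda\log Y$ and $\Lambda/\ell$ times the weighted suprema of $\mathsf b$ and $\mathsf a$. The errors from the cutoff are $O(\Lambda)$ and are supported in $|z|\ge Y/4$. Absorbing as before, including the term $e\rho'_x$, gives
$$\|\rho'_x\|_{4,z}+\|\rho'_y\|_{3,z}\le\Lambda\big(\delta+Y^{-1/2}+|c||k|^{-N/2}\big)\langle z\rangle^{1/2}.$$
Finally $\rho'_x(0)=-c\,\zeta_x^\pm(0)$, so $|c|\le\Lambda(\delta+Y^{-1/2})$. ∎

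### 3.3 Solution of the Riccati equation

**Proposition 3.3.** *On $\mathbb D_Y$ there are solutions $\psi=e^{i\phi}$ and $\psi^*=e^{-i\phi^*}$ of the Schrödinger equation and its transpose, holomorphic in $k$, with $\psi^*(k)=\overline{\psi(\bar k)}$. They satisfy*
$$|(\phi-\hat\phi)(0)|+\|\nabla(\phi-\hat\phi)\|_{C^d}\le\Lambda|k|^{-N}.\tag{3.4}$$
*They depend continuously on the datum, on bounded sets with the local topology. Along a curve of data that is $C^1$ in $C_b^\infty$ they are $C^1$, and (3.4) may be differentiated. For $|z|\le Y^{1/4}$, the phases at levels $\kappa$ and $\kappa+1$ agree at $0$, and their gradients differ by $O(\Lambda Y^{-3/8})$.*

*Proof.* Let $b>0$. For $f$ supported in $\mathbb D_{2Y}$, let $\mathcal I^\pm f=\rho-c\zeta^\pm-c'$, where $\rho$ is given by Lemma 3.1. The constants are chosen so that $\mathcal I^\pm f$ and its $x$-derivative vanish at $0$. By Lemma 3.2(i), $\partial_x\mathcal I^\pm$ has norm at most $\Lambda$ in the uniformly local $H^{d+4}$ norm, and $\mathcal L^\pm\mathcal I^\pm-I$ has norm at most $\Lambda|k|^{-N}$.

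Put $E=\hat\phi_x^2-i\hat\phi_{xx}+q-\hat\phi_y=O(\Lambda|k|^{-N})$. The equation
$$f=\chi(z/Y)\big(E+(\partial_x\mathcal I^+f)^2+f-\mathcal L^+\mathcal I^+f\big)$$
is solved by contraction, and $\phi=\hat\phi+\mathcal I^+f$ satisfies (2.4) on $\mathbb D_Y$. In the same way we solve
$$\gamma_y-2\phi_x\gamma_x-i\gamma_{xx}=0\quad\text{on }\mathbb D_Y,\qquad \gamma=\zeta^-+\mathcal I^-f'.$$
Then $\psi^*=\gamma_x/\psi$ solves the transposed equation. For $b<0$ define $\psi$ and $\psi^*$ by conjugation.

Holomorphy and differentiability follow from the contraction. If the data converge locally, every subsequential limit of the fixed points solves the limiting equation, and uniqueness gives continuity. The last assertion is Lemma 3.2(ii), applied first to the difference of the two functions $\phi$ and then to the difference of the two functions $\gamma$. ∎

## 4 Approximation of the Cauchy kernel on the contour

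Let $U=\{\kappa\le|k|\le R,\ |\operatorname{Im}k|\ge|k|^{-M}\}$, with upper and lower parts $U_\pm$. A quantity is *negligible* if it is $O(R^CY^{-1/10})$ with $C$ independent of $A$. We take $A$ so large that negligible quantities are $O(R^{-N})$. Write $\omega=\omega(\psi(k),\psi^*(k'))$.

**Lemma 4.1.** *After $\psi^*(k)$ and $\overline{\psi(\bar k)}$, $k\in U_+$, are divided by a holomorphic factor $c(k)=1+O(|k|^{-N/3})$, there is a holomorphic function $H$ on $U\times U$ such that*
$$G(z;k,k')=\frac1{k-k'}+H(k,k')+\int_0^z\omega$$
*has the following properties.*

*(a) We have $G(k,k')=-\overline{G(\bar k',\bar k)}$. At $z=0$, with integrals along $y=0$,*
$$G=-i\int_0^{Y^{1/4}}\psi\psi^*dx\ \text{ on }U_+\times U_-,\qquad G=i\int_{-Y^{1/4}}^0\psi\psi^*dx\ \text{ on }U_-\times U_+ .$$

*(b) If $|k'|\le|k|$, then $H=H^\circ+O(|k|^{-M})$, where $H^\circ=O(1/|k|)$ is holomorphic in $k$ across the real axis. For $|k'|\ge|k|^{1/2}$, $H^\circ$ is the truncated series $\hat G(0)-(k-k')^{-1}$. For $|k'|\le|k|^{1/2}$, $G(0)$ has the expansion $D^{-1}(\hat\psi(k)\psi^*(k'))$ up to order $k^{-p}$, with remainder $O(|k'|^C|k|^{-p-1})$.*

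*(c) Let $|z|\le R$ and $|k-k'|\ge|k'|^{-M}$. Up to a negligible error, $|G|\le C|k|^{-1}|\psi\psi^*|$ if $|k|\ge|k'|^2$, and $|G|\le|k'|^C|\psi\psi^*|$ otherwise.*

*(d) The functions $H$ at levels $\kappa$ and $\kappa+1$ differ negligibly on their common domain.*

*Proof.* We work on the larger set $\Omega=\{\kappa/2<|k|<4R,\ |\operatorname{Im}k|>|k|^{-M}/2\}$. By symmetry we may assume $|k'|\le|k|$ in the estimates.

*Step 1: a direction of decay.* Put $\Phi=(\phi+\phi^*)/2$, $\theta=\Phi(k)-\Phi(k')$ and $\vartheta=\operatorname{Im}\theta$. Then $|\psi(k)\psi^*(k')|\asymp e^{-\vartheta}$. We claim that
$$|\nabla\vartheta|\ge\epsilon_0:=\min(1,|k-k'|)\,|k|^{-M-2}.\tag{4.1}$$
The expansion of $\nabla\Phi$ has real coefficients, so $\operatorname{Im}\Phi_x(k)=b(1+o(1))$. This proves (4.1) when $k$ and $k'$ lie in opposite half-planes.

In the same half-plane, take divided differences in the expansion and use Cauchy's estimate for the remainder. This gives $\theta_x=(k-k')(1+o(1))$ and
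$$\theta_y/\theta_x=k+k'+W(1/k,1/k')+O(|k'|^{C-N}),$$
where $W$ is analytic near $0$, uniformly in $z$, and real for real arguments. Thus $|\operatorname{Im}(\theta_y/\theta_x)|\ge|b+b'|/2$, where $b'=\operatorname{Im}k'$. Now $|\nabla\vartheta|\ge|\theta_x|^2|\operatorname{Im}(\theta_y/\theta_x)|/|\nabla\theta|$ gives (4.1).

*Step 2: integration.* Suppose that $|k-k'|\ge Y^{-1/8}$. From each $z\in\mathbb D_{Y^{1/2}}$, the ascending gradient curve of $\vartheta$ reaches the level $\vartheta=Y^{2/3}$ within $\mathbb D_{Y/2}$. Let $z^\sharp$ be its endpoint for $z=0$, and put $G^\sharp(z)=-\int_z^{z^\sharp}\omega$.

The endpoints depend continuously on $z$. Hence any two of them are joined by a lattice path of length $O(Y^2)$ on which $\vartheta\ge Y^{2/3}-R^C$. Up to an exponentially small error, $G^\sharp(z)$ can therefore be computed along the gradient curve from $z$. It follows that $\Gamma=G^\sharp/(\psi\psi^*)$ is $O(|k|/\epsilon_0)$. It solves
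$$(D+Q)\Gamma=1,\qquad(-i\partial_y+Q')\Gamma=\phi_x(k)+\phi_x^*(k'),\tag{4.2}$$
where $(Q,Q')=\nabla(\phi(k)-\phi^*(k'))$.

Integration along a gradient curve of length $Y^{1/4}$ also gives a comparison principle. If $|\Gamma'|\le Y$ and $\Gamma'$ solves (4.2) with error at most $\delta$ on that curve, then at its initial point
$$|\Gamma-\Gamma'|\le C\delta/\epsilon_0+e^{-Y^{1/10}}.\tag{4.3}$$

*Step 3: expansions.* If $|k'|\ge|k|^{1/2}$, compare $\Gamma$ with the truncated $\hat\Gamma$. By (3.4) and (4.3), they differ by $O(|k|^{C-N/2})$ when $|k-k'|\ge|k|^{-M}/4$.

If $|k'|\le|k|^{1/2}$, take $J=3M+10$ and
$$\Gamma'=\sum_{j<J}(-Q^{-1}D)^jQ^{-1}.$$
The error $\delta_1$ in the first equation of (4.2) is $O(|k|^{-J})$ with its derivatives. The error $\delta_2$ in the second is $O(|k|)$ with its derivatives. Compatibility of (4.2) gives $(D+Q)\delta_2=(-i\partial_y+Q')\delta_1$. Since $|Q|\asymp|k|$, iterating this relation $J$ times gives $\delta_2=O(|k|^{1-J})$. Hence $\Gamma-\Gamma'=O(|k|^{-2M})$. In $\Gamma'$ we may replace $\phi(k)$ by $\hat\phi(k)$, which is holomorphic across the real axis.

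*Step 4: holomorphy.* In opposite half-planes define $G(0)$ by (a). It differs negligibly from $G^\sharp(0)$.

On $\Omega_+\times\Omega_+$, keep $z^\sharp$ fixed while $(k,k')$ moves by $Y^{-2}$. This gives local holomorphic versions of $G^\sharp(0)$, which agree up to $O(e^{-Y^{1/10}})$ by (4.3). Patch them with a partition of unity. The region $|k-k'|>Y^{-1/8}$ is pseudoconvex. By Hörmander's theorem [7, §4.4], the resulting $\bar\partial$ error has a primitive whose $L^2$ norm is larger by at most a power of the diameter. Subtracting it, we obtain a holomorphic function which, on a slightly smaller region, is exponentially close to $G^\sharp(0)$.

Expand this function in a Laurent series in $k-k'$. It is $O(R^C/|k-k'|)$ down to $|k-k'|=2Y^{-1/8}$. Hence the terms of degree at most $-2$ are negligible for $|k-k'|\ge R^{-M-1}$. Let $c(k')$ be the residue, which is $1+O(|k'|^{-N/3})$ by Step 3. Remove the singular part and divide by $c(k')$. This defines $H$ on $U_+\times U_+$, and the symmetry in (a) defines it on $U_-\times U_-$.

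Properties (b) and (c) follow from Steps 2 and 3, with the maximum principle near the diagonal. Property (d) follows in the same way from (4.3) and Proposition 3.3. ∎

For a measure $\mu$ on $\mathbb C^2$ put
$$G_\mu(\lambda,\lambda')=\frac1{\lambda-\lambda'}+\int\frac{d\mu(k,k')}{(\lambda-k)(\lambda'-k')},$$
and define
$$\Sigma_\kappa=\{|k|\le\kappa+1\}\cup\{|\operatorname{Im}k|\le\langle k\rangle^{-m}\},\qquad V=\{|k|\ge\kappa+2,\ |\operatorname{Im}k|\ge2|k|^{-m}\}.$$

**Proposition 4.2.** *There are complex measures $\nu_j$, $j\ge\kappa_0$, compactly supported in $\Sigma_j^2$, such that*
$$\int\langle k\rangle^{2m}\langle k'\rangle^{2m}\,d|\nu_j|\le C/R_{j-1}.\tag{4.4}$$
*For $\mu_\kappa=\sum_{j\le\kappa}\nu_j$, the kernel $G_\kappa=G_{\mu_\kappa}$ has the symmetry in (a) on $V^2$, and*
$$|G_\kappa(\lambda,\lambda')-G(0;\lambda,\lambda')|\le R^{-1/2}\qquad(\lambda,\lambda'\in V,\ |\lambda|,|\lambda'|\le R^{1/2}).\tag{4.5}$$

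*Proof.* Let $\mathcal C_\kappa$ be the part of $\partial U$ in $|k|<R$, oriented counterclockwise about $0$. For $\Theta$ holomorphic near $\Sigma_\kappa^2$ put
$$\mathcal H_\kappa(\Theta)=(2\pi i)^{-2}\iint_{\mathcal C_\kappa^2}H\,\Theta\,dk\,dk' .$$
Suppose that $|\Theta|\le\langle k\rangle^{2m}\langle k'\rangle^{2m}$ on the part of $\Sigma_{\kappa+1}^2$ where $|k|,|k'|\le2R_{\kappa+1}$.

In $\mathcal H_{\kappa+1}$, consider the region $|k|\ge\max(|k'|,R_\kappa)$ and pair $k$ with $\bar k$. By (b) and Cauchy's estimate for $\Theta$, the paired integrand is $O(|k|^{5m-M})$. This region therefore contributes $O(1/R_\kappa)$, and so does the symmetric one. The remaining part differs negligibly from $\mathcal H_\kappa$, by (d) and Cauchy's theorem.

Thus $\mathcal H_{\kappa+1}-\mathcal H_\kappa$ has norm $O(1/R_\kappa)$. The Hahn–Banach and Riesz theorems represent it by a measure $\nu_{\kappa+1}$. The first functional $\mathcal H_{\kappa_0}$ is represented in the same way. Finally, (4.5) is Cauchy's formula on $U$: by (b), the omitted arcs $|k|=R$ contribute $O(R^{-1}\log R)$. ∎

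## 5 Tau-functions

Put $\mu=\sum_j\nu_j$. For a zero-free function $g$ define
$$\mathcal K_g(k,k')=\frac{g(k')/g(k)-1}{k'-k},\qquad \tau_\mu(g)=\sum_{n\ge0}\frac1{n!}\int\det\big(\mathcal K_g(k_a,k'_b)\big)_{a,b\le n}\prod_ad\mu(k_a,k'_a).$$
For $g=e_t$, with $t$ in a bounded subset of $\mathbb R^p$, we have
$$|\mathcal K_g(k,k')|\le Cw(k)w(k'),\qquad w(k)=\langle k\rangle^p\exp\big(C|\operatorname{Im}k|\langle k\rangle^{p-1}\big).\tag{5.1}$$
On $\Sigma_j$, $w\le\langle k\rangle^pe^{Cj^p}$. Each $t$-derivative costs a factor $\langle k\rangle^p\langle k'\rangle^p$. By (4.4) and Hadamard's inequality, the series converges, and $\tau_{\mu_\kappa}(e_t)\to\tau_\mu(e_t)$ with all derivatives of order less than $m/p$. The convergence and the bounds are uniform on bounded sets of data.

For a finitely supported measure, $\tau_\mu(e_t)$ is a Gram-type determinant, and hence a tau-function [13]. By approximation, $\tau_{\mu_\kappa}(e_t)$ is a tau-function as well.

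Let $r=\prod_a(1-k/\lambda_a)/(1-k/\lambda'_a)$ have distinct zeros and poles in $V$. Partial fractions give
$$\mathcal K_r=\sum_{a,b}\frac{(\mathsf C^{-1})_{ba}}{(\lambda_a-k)(\lambda_b'-k')},\qquad\text{so}\qquad \tau_{\mu_\kappa}(r)=\frac{\det G_\kappa(\lambda_a,\lambda'_b)}{\det\mathsf C}.\tag{5.2}$$
In particular, $G_\kappa$ is the kernel $G(0;\cdot,\cdot)$ of this tau-function.

Fix $t\in\mathbb R^p$. We approximate $e_t$ by
$$r_\kappa=\prod_{j\le p,\ t_j\ne0}\ \prod_{a=1}^{n_j}\frac{1+i\epsilon_{ja}k^j}{1-i\epsilon_{ja}k^j},\qquad\epsilon_{ja}=\frac{\operatorname{sgn}t_j}{\big(\kappa(2j+a/n_j)\big)^j},$$
where $n_j\asymp\kappa^j$ is chosen so that $2\sum_a\epsilon_{ja}\to t_j$. Then $r_\kappa\to e_t$ locally uniformly. Also $|r_\kappa|=1$ on $\mathbb R$, and $|r_\kappa'/r_\kappa|\le C\langle k\rangle^{p-1}$ near $\Sigma_\kappa$. So (5.1) holds for $r_\kappa$ on $\Sigma_\kappa$, and by (4.4)
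$$\tau_{\mu_\kappa}(r_\kappa)\to\tau_\mu(e_t),\qquad \partial_n\tau_{\mu_\kappa}(r_\kappa)\to\partial_n\tau_\mu(e_t)\quad(n\le p).\tag{5.3}$$
Here $\partial_n\tau(g)$ is the derivative of $\tau(ge^{isk^n})$ at $s=0$.

We call the zeros $\lambda_a$ and the poles $\lambda_a'=\bar\lambda_a$ of $r_\kappa$ the *nodes*. There are $O(\kappa^p)$ of them. They have modulus comparable to $\kappa$, lie in fixed nonreal sectors and are $c\kappa^{1-p}$-separated. Moreover $|\lambda_a-\lambda'_b|\ge c\kappa$. Cauchy's determinant formula gives $|\det\mathsf C|\ge\exp(-\kappa^{2p+1})$. Since $\log R=\kappa^{2p+2}$, *errors $O(R^{-c})$ in the entries change the quotient (5.2) by $o(1)$.*

For a pair of nodes, $\psi(\lambda_a)\psi^*(\lambda'_b)$ decays at rate at least $1$ along some ray from $0$ that depends only on the nodes. Let $\mathcal G(\lambda_a,\lambda'_b)$ be $-\int\omega$ over the initial segment of length $Y^{1/10}$. In $\omega$ we use here the functions of Proposition 3.3, without the factor $c$. Put
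$$\Delta_\kappa=\det\mathcal G(\lambda_a,\lambda'_b)/\det\mathsf C .$$
By Lemma 4.1, (4.5) and (5.2),
$$\Delta_\kappa=(1+o(1))\,\tau_{\mu_\kappa}(r_\kappa)+o(1)\longrightarrow\tau_\mu(e_t).\tag{5.4}$$
The first equality persists when the nodes move by at most $\kappa^{-p-1}$, and $\Delta_\kappa$ then stays bounded. By Cauchy's estimate,
$$\big|\partial_{\lambda_a}\det\mathcal G\big|+\big|\partial_{\lambda'_a}\det\mathcal G\big|\le\kappa^C|\det\mathsf C|,\qquad |\partial_{\lambda_a}\Delta_\kappa|+|\partial_{\lambda'_a}\Delta_\kappa|\le\kappa^C,\tag{5.5}$$
with $C$ depending only on $p$.

**Proposition 5.1.** *The function $\mathcal T[\hat\tau](t)=\tau_\mu(e_t)$ does not depend on $p,m,N,A$. It is a smooth real tau-function with the same Taylor series at $0$ as $\hat\tau$. It and its derivatives are jointly continuous in $(\hat\tau,t)$ on bounded sets of data with the local topology. For real $a_n$,*
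$$\mathcal T[e^{\sum a_nt_n}\hat\tau]=e^{\sum a_nt_n}\,\mathcal T[\hat\tau].$$

*Proof.* Let $\phi'$ come from a much larger choice of the parameters. For each node $\lambda$, solve $\phi_x(0,\tilde\lambda)=\phi'_x(0,\lambda)$. This gives $\tilde\lambda-\lambda=O(\Lambda\kappa^{-N})$. The difference $\phi'(\cdot,\lambda)-\phi(\cdot,\tilde\lambda)$ satisfies Lemma 3.2(ii) with $f=0$. On $\mathbb D_{Y^{1/10}}$, therefore, $\psi'(\lambda)$ is $\psi(\tilde\lambda)$ times a constant $1+O(\Lambda\kappa^{-N})$, up to a negligible relative error. The same holds for $\psi^*$, by conjugation.

By (5.4) and (5.5), the two sequences $\Delta_\kappa$ have the same limit. Since $p$ and $m$ are arbitrary, $\mathcal T$ is smooth and satisfies every Hirota equation. It is real by (5.2) and the symmetry of $G_\kappa$.

Each $\Delta_\kappa$ is continuous in the datum, and (5.4) is uniform on bounded sets. With the uniform bounds on the $t$-derivatives, this gives the joint continuity.

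Multiplying $\hat\tau$ by $e^{\sum a_nt_n}$ multiplies $\Delta_\kappa$ by
$$\exp\sum_{n\le N}\frac{ia_n}{n}\sum_b\big(\lambda_b^{-n}-\lambda_b'^{-n}\big),$$
which tends to $e^{\sum a_nt_n}$.

Finally, both $G_\kappa$ and $G(0)$ have expansions to order $p$ in $1/k$ and $1/k'$ in nonreal sectors, by (4.4) and Lemma 4.1(b). Compare them by (4.5) at points of modulus comparable to $R^{1/(2p+2)}$. The coefficients of total order at most $p$ differ by $O(R^{-c})$. As $p$ is arbitrary, the consequence of (2.1) noted in Section 2 identifies the Taylor series. ∎

The next result gives both the initial condition and uniqueness.

**Proposition 5.2.** *Let $L(s)$ be a solution as in Theorem 1.1(ii), and let $\hat\tau_0$ be a datum of $L(0)$. There are data $\hat\tau_s$ of $L(s)$ and constants $c(s)>0$ such that*
$$\mathcal T[\hat\tau_0](t+s\mathbf e_n)=c(s)\,\mathcal T[\hat\tau_s](t).$$

*Proof.* Choose the first derivatives of $\hat\tau_s$ at $0$ by integrating $\partial_s\partial_j\log\hat\tau_s(0)=\partial_n\partial_j\log\hat\tau_s(0)$. By (S1), $\partial_s\hat\psi=i(B_n-k^n)\hat\psi$. Take $p\ge n$.

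At a node put
$$\sigma=\partial_s\phi-B_n\psi/\psi+k^n .$$
The zero-curvature equation shows that $\sigma$ solves the linearization of (2.4). So does $\partial_k\phi$. By (3.4), $\sigma(0)$ and $\nabla\sigma$ are $O(\Lambda\kappa^{-N})$. Apply Lemma 3.2(ii) to $\sigma-\beta\,\partial_k\phi$, where $\beta=\sigma_x(0)/\partial_k\phi_x(0)$. On $\mathbb D_{Y^{1/10}}$ we obtain, up to a negligible relative error,
$$\partial_s\psi=i(B_n-k^n)\psi+\alpha\psi+\beta\,\partial_k\psi,\qquad \alpha,\beta=O(\Lambda\kappa^{-N}).$$
The conjugate formula holds for $\psi^*$. By (2.3), up to a negligible error,
$$\partial_s\mathcal G=i[\psi(\lambda),\psi^*(\lambda')]_n(0)-i(\lambda^n-\lambda'^n)\mathcal G+(\alpha+\alpha'+\beta\partial_\lambda+\beta'\partial_{\lambda'})\mathcal G .\tag{5.6}$$
By (5.5), the last term contributes $o(1)$ to $\partial_s\Delta_\kappa$.

Now restore the factors $c$, whose product over the nodes is $1+o(1)$. By (2.2) and Lemma 4.1(b), the first term of (5.6) is a fixed bilinear expression in the first $n$ coefficients of $G(0;\lambda,\xi)$ and $G(0;\xi,\lambda')$ at $\xi=\infty$. The same expression, formed from $G_\kappa$, is the derivative $\partial_nG$ at $t=0$ for the tau-function $\tau_{\mu_\kappa}$. Comparing by (4.5) at $|\xi|\asymp R^{1/(2p+2)}$, we see that the two sets of coefficients differ by $O(R^{-c})$.

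Differentiating the determinant identity (2.1) for $\tau_{\mu_\kappa}$ in $t_n$ therefore gives
$$\partial_s\Delta_\kappa=\partial_n\tau_{\mu_\kappa}(r_\kappa)-\tau_{\mu_\kappa}(r_\kappa)\,\partial_n\tau_{\mu_\kappa}(1)+o(1),$$
locally uniformly in $s$. By (5.3) and (5.4), $\mathcal T_s=\mathcal T[\hat\tau_s]$ satisfies
$$\partial_s\mathcal T_s=\partial_n\mathcal T_s-\partial_n\mathcal T_s(0)\,\mathcal T_s .$$
Integration along characteristics proves the assertion. ∎

## 6 Nondegeneracy of tau-functions

**Proposition 6.1.** *For every datum and every real $t$, $\mathcal T[\hat\tau](t)>0$.*

*Proof.* Since $\mathcal T$ is real and $\mathcal T(0)=1$, it suffices to exclude a zero. Suppose that $\tau_\mu(g)=0$ for some $g=e_t$. Fredholm's theorem, applied with the weight (5.1), gives a function $f\not\equiv0$ with $|f|\le Cw$ and
$$f(k)=-\int\mathcal K_g(k,\xi')f(\xi)\,d\mu(\xi,\xi').$$
This formula extends $f$ to an entire function with the same bound. We show that $f=0$.

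At level $\kappa$ define, on $V$,
$$\alpha(k)=\int\frac{f(\xi)\,d\mu_\kappa}{k-\xi'},\qquad\beta(k)=\int\frac{g(\xi')f(\xi)\,d\mu_\kappa}{k-\xi'},\qquad F=\frac\beta g .$$
By (4.4), $|\alpha|+|\beta|\le C/|k|$ uniformly in $\kappa$. Moreover
$$F=f+\alpha+\eta,\qquad \eta(k)=\int\mathcal K_g(k,\xi')f(\xi)\,d(\mu-\mu_\kappa),\qquad|\eta|\le R^{-1/2}w,\tag{6.1}$$
and $\eta$ is entire.

*Step 1: a vanishing identity.* Let $S_\pm$ be the boundaries of $\{|k|\ge\kappa+3,\ \pm\operatorname{Im}k\ge3|k|^{-m}\}$, oriented from left to right. Define $S'_\pm$ in the same way with $4$ in place of $3$. On these contours $|F|\le e^{C\kappa^p}/|k|$. For $\lambda\in S'_\pm$, Cauchy's formula and (6.1) give
$$\frac1{2\pi i}\Big(\int_{S_-}-\int_{S_+}\Big)G_\kappa(k,\lambda)F(k)\,dk=\int\frac{\eta(\xi)\,d\mu_\kappa}{\lambda-\xi'}=O\big(R^{-1/2}/|\lambda|\big).\tag{6.2}$$

Put $F^*(k)=\overline{F(\bar k)}$ and
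$$J_{\sigma\sigma'}=\int_{S_\sigma}\int_{S'_{\sigma'}}G_\kappa(k,k')F(k)F^*(k')\,dk'\,dk .$$
By (6.2), $J_{+\sigma'}-J_{-\sigma'}=O(R^{-1/2}e^{C\kappa^p})$.

The symmetry of $G_\kappa$ gives $\overline{J_{++}}=-J_{--}$ after the two lower contours are exchanged. The residue produced by this exchange is a multiple of $\int_{S_-}FF^*$. This integral vanishes, because $FF^*=\beta(k)\overline{\beta(\bar k)}$ is holomorphic below $S_-$ and is $O(|k|^{-2})$.

Let $S^R_\pm$ be the part of $S_\pm$ in $|k|\le R^{1/2}$, and put
$$\Psi_\pm(x)=\int_{S_\pm^R}\psi(x,0,k)F(k)\,dk,\qquad N_+=\int_0^{Y^{1/4}}|\Psi_+|^2dx,\qquad N_-=\int_{-Y^{1/4}}^0|\Psi_-|^2dx .$$
In $J_{+-}$ and $J_{-+}$, move $S'$ onto $S$, truncate, and use (4.5) and Lemma 4.1(a). This gives $J_{+-}=-iN_+$ and $J_{-+}=iN_-$, with errors $O(R^{-1/2}e^{C\kappa^p}\log^2R)$. Combining these relations,
$$N_++N_-\le R^{-1/3}.\tag{6.3}$$

*Step 2: an estimate near the real axis.* Put $\epsilon=1/(100m)$. Let $\lambda\in S'_+$, with $2\kappa\le|\lambda|\le R^\epsilon$, and put $X=|\lambda|^m$. Thus $X\operatorname{Im}\lambda=4$.

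By Lemma 4.1(a) and (4.5), the integral over $S_-$ in (6.2) is
$$i\int_{-Y^{1/4}}^0\Psi_-(x)\,\psi^*(x,0,\lambda)\,dx+O(R^{-1/3}).$$
This is $O(R^{-1/10})$, by (6.3) and the exponential decay of $\psi^*$ for $x<0$. Hence the integral over $S_+$ is $O(R^{-1/10})$ as well.

By (6.3) we also have $\int_0^X\Psi_+\psi^*(x,0,\lambda)\,dx=O(R^{-1/10})$. Adding $i$ times this integral moves the base point, so
$$\int_{S_+^R}G\big((X,0);k,\lambda\big)F(k)\,dk=O(R^{-1/10}).$$

Keeping the endpoints fixed, move the tails of the contour up to $\operatorname{Im}k=|k|^{-p}$. We cross the pole $k=\lambda$, whose residue is $F(\lambda)$. On the new tails $|g|^{\pm1}\le C$. Everywhere on the new contour
$$|\psi(X,0,k)\psi^*(X,0,\lambda)|\le Ce^{-X\operatorname{Im}k/2}.$$

Define
$$h(a)=\sup\{|\beta(k)|:\ |k|\ge a,\ \operatorname{Im}k\ge4|k|^{-m}\}\le C/a .$$
For $|k|\le|\lambda|^{25}$ on the new contour we have $X\operatorname{Im}k\ge|\lambda|^{25p}$, because $m\ge50p$. For larger $|k|$ we use Lemma 4.1(c) together with $|\beta|\le Ch(|\lambda|^{25})^{1/2}|k|^{-1/2}$. We conclude that
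$$|\beta(\lambda)|\le C\,h(|\lambda|^{25})^{1/2}+e^{-|\lambda|^{p+2}}+CR^{-\epsilon}.\tag{6.4}$$
This also holds for $|\lambda|\ge R^\epsilon$, since $|\beta(\lambda)|\le C/|\lambda|$.

*Step 3: iteration.* Let $a\ge2\kappa$, and consider the region $|k|>a$ above $S'_+$. Seen from points with $|k|\ge10a$, the arc $|k|=a$ has harmonic measure less than $1/2$. The two-constants theorem and (6.4) give
$$h(10a)\le C\max\big(h(a^{25})^{1/4},\ e^{-a^{p+2}/2},\ R^{-\epsilon/2}\big).$$
Iterate this along $a_0=2\kappa$, $a_{j+1}=a_j^{20}$. After $I$ steps, with $20^I\asymp\log R$, we have $a_I\ge R$. Also $4^I\le C(\log R)^{1/2}=C\kappa^{p+1}$. Therefore
$$h(20\kappa)\le C\exp(-c\kappa^{p+1}).$$
The same argument with $X<0$ applies in the lower half-plane.

On the circle $|k|=20\kappa$ we have $|g|^{-1}\le e^{C\kappa^p}$. By (6.1), $f=O(1/\kappa)$ on the part of this circle where $|\operatorname{Im}k|\ge4|k|^{-m}$. On the rest, $|f|\le Cw\le C\kappa^p$. Letting $\kappa\to\infty$, we see that $f$ is a polynomial with $f(20i\kappa)\to0$. Hence $f=0$, a contradiction. ∎

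## 7 Proofs of the main results on the flow

*Proof of Theorem 1.1.* For $L\in\mathcal P$, let $\mathcal T_L$ be the tau-function constructed from the datum whose first derivatives vanish at $0$. Put $\tau=\mathcal T_{L_0}$. By Propositions 5.1 and 6.1 it is a smooth positive tau-function. So $L(t)=L_\tau(t)$ is a global self-adjoint solution of (1.2).

The translates $L_0^z=L_0(\cdot+z)$ solve the first and second equations of the hierarchy. Propositions 5.1 and 5.2 show that $\tau(t+z)$ and $\mathcal T_{L_0^z}(t)$ differ by the exponential of an affine function of $t$. Consequently
$$L(t+z)=L_{\mathcal T_{L_0^z}}(t).\tag{7.1}$$
At $t=0$ the right side is $L_0(z)$, by the statement on Taylor series in Proposition 5.1. This is the initial condition.

Let $L_0$ range over a bounded set. The closure of the set of all translates is compact in the local topology. On this compact set, and for $t$ in a compact subset of $\mathbb R^p$, the function $\mathcal T$ is continuous and positive. It is therefore bounded below, and its derivatives are bounded above. By (7.1) and (S1), all derivatives of all coefficients of $K(t)L_0$ are uniformly bounded. This completes (i) and proves the boundedness in (iii).

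The right side of (7.1) is uniformly continuous on the same compact set, together with its derivatives. This gives both continuity statements in (iii).

For (ii), apply Proposition 5.2 to each translate of $L(s)$. It shows that the coefficients of $L(s)$ at $z$ are those of $L_{\mathcal T_{L_0^z}}(s\mathbf e_n)$. By (7.1), $L(s)=K(s\mathbf e_n)L_0$. Applying (ii) in one variable at a time gives the group law. ∎

*Proof of Theorem 1.2.* Equation (1.1) is the zero-curvature equation for $B_2$ and $B_3$, so the first assertion follows from Theorem 1.1.

The map $K(t)$ commutes with translations. On bounded sets it is continuous in $C_b^\infty$, and so is its inverse $K(-t)$. Hence it maps the compact hull of an almost periodic $L_0$ homeomorphically and equivariantly onto the hull of $K(t)L_0$. Almost periodicity and the frequency module are therefore preserved. ∎

## 8 Sufficient conditions on the potential

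*Proof of Theorem 1.3.* (A) We seek $P=k+\sum_{j\ge1}a_jk^{-j}$ with $P_y=(P^2-iP_x+q)_x$. Put $a_1=-q/2$. The remaining equations are
$$\partial_ya_j=\partial_x\Big(2a_{j+1}-i\partial_xa_j+\sum_{0<l<j}a_la_{j-l}\Big).$$
Suppose that $a_1,\dots,a_j$ come from $C_b^\infty(\mathbb T^\nu\times\mathbb R)$ and have means independent of $y$. Then $\partial_ya_j$ has mean zero. By the Diophantine condition there is a unique solution $a_{j+1}$ in the same class with mean zero.

The form $P\,dx+(P^2-iP_x+q)\,dy$ is closed. Its primitive $\phi$ gives a formal solution $e^{i\phi}=We^{ikx+ik^2y}$ of the Schrödinger equation, with $W=1+O(D^{-1})$. The operator $L=WDW^{-1}$ satisfies $\partial_yL=i[B_2,L]$ and $D=L+\sum a_jL^{-j}$. Its coefficients are thus differential polynomials in the $a_j$, and they belong to $C_b^\infty$.

The adjoint $L^*$ satisfies the same equation with the same $q$. Its series $P$ has the complex conjugate coefficients of $P-D\log(\psi\psi^*)$. The coefficients of $\psi\psi^*$ are differential polynomials in the $a_j$, so this series has the same real means as $P$. Uniqueness in the recursion gives $L^*=L$.

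(B) Take $L=(D^2+q)^{1/2}$.

(C) Take $L=D+\sum_a\epsilon_a\varphi_aD^{-1}\bar\varphi_a$. This operator is self-adjoint, has coefficients in $C_b^\infty$, and satisfies $2u_1=q$. The equation $\partial_yL=i[B_2,L]$ follows from
$$[B_2,fD^{-1}f^*]_-=(B_2f)D^{-1}f^*-fD^{-1}(B_2^Tf^*).\qquad∎$$
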